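\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\noi{\noindent}
\def\e{\varepsilon}
\def\p{\partial}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\sq{\hfill$\square$\par\medskip}
\def\cX{{\cal X}}
\def\cT{{\cal T}}
\def\cE{{\cal E}}
\def\cN{{\cal N}}
\def\cR{{\cal R}}
\def\cG{{\cal G}}
\begin{document}

\centerline{\Large\bf Painlev\'e Universality at the Gradient Catastrophe}
\vskip 3mm
\centerline{\Large\bf for Nonintegrable Focusing Schr\"odinger Equations}
\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the semiclassical limit of the focusing equations $i\e\p_t\psi+\frac12\e^2\p_x^2\psi+V(|\psi|^2)\psi=0$ with analytic $V$, including all powers, at the time when the limiting elliptic system breaks down. Dubrovin, Grava, Klein and Moro conjectured that $\psi$ is then described by the tritronqu\'ee solution of the first Painlev\'e equation, whatever $V$ may be. This had been proved in the integrable cubic case, by inverse scattering. We prove it for general $V$, for a nonempty open set of periodic analytic data, independent of $\e$, whose breakdown occurs at the peak of the amplitude. The asymptotic formula holds through the catastrophe and until the first pole of the Painlev\'e function, with error $O(\e^{3/5})$. The proof uses an amplitude-phase system in spaces of analytic functions with time dependent width, and makes no use of integrability.
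\end{abstract}

\noi AMS Classification: Primary 35Q55. Secondary 35B25, 35B40, 34M55.\par
\noi Key words: Semiclassical limit, gradient catastrophe, universality, tritronqu\'ee solution, analytic spaces.

\section{Introduction}

This paper is devoted to the behaviour as $\e\to0$ of solutions of the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}
i\e\,\p_t\psi+\tfrac12\e^2\p_x^2\psi+V(|\psi|^2)\psi=0 , \label{nls}
\end{equation}
where $x\in\mathbb R$ and $V$ is real analytic on $(0,\infty)$ with $V'>0$. For nonvanishing $\psi$, the functions $n=\log|\psi|^2$ and $v=\e\,\Im(\psi_x/\psi)$ satisfy
\begin{equation}
n_t+vn_x+v_x=0,\qquad v_t+vv_x-c(n)^2n_x=\e^2\p_xP[n], \label{mad}
\end{equation}
with $c(n)=(e^nV'(e^n))^{1/2}$ and $P[n]=\frac14n_{xx}+\frac18n_x^2$. The case $\e=0$ of \eqref{mad} will be called the limiting system. Its characteristic speeds $v\mp ic$ are complex, so that it is naturally solved for analytic data. Its solutions may break down in finite time, by a gradient catastrophe whose generic form is a square root cusp (the elliptic umbilic).

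Dubrovin \cite{D} proposed that Hamiltonian perturbations of a first order system behave near such a point in a way which depends neither on the data nor on the equation. The elliptic form of that conjecture was stated by Dubrovin, Grava and Klein \cite{DGK} for the cubic equation, and by the same authors with Moro \cite{DGKM} for a class of systems containing \eqref{nls}. Place the catastrophe at $x=t=0$, with limiting values $(n,v,c)=(n_0,0,c_0)$. The conjecture asserts that for $x$ and $t$ of order $\e^{4/5}$ the solution $(n^\e,v^\e)$ of \eqref{mad} satisfies
\begin{equation}
c_0(n^\e-n_0)+iv^\e\simeq {\rm const}\ \e^{2/5}\,\Omega\big(\kappa\,\e^{-4/5}(ix-c_0t)\big), \label{conj}
\end{equation}
where $\kappa$ is a constant and $\Omega$ is the tritronqu\'ee solution of $\Omega''=6\Omega^2-\xi$.

The earlier results fall into two groups. In the first one the equation is integrable, and the proofs rest on Riemann-Hilbert problems. The hyperbolic form of the conjecture was proved in that way for the Korteweg-de Vries equation \cite{CG}. The result closest to ours is that of Bertola and Tovbis \cite{BT}, who proved \eqref{conj} for the cubic equation under assumptions on the scattering data, and who also described the spikes created at the poles of $\Omega$. A similar result holds for the sine-Gordon equation \cite{LM}. In the second group the nonlinearity is general, and convergence to the limiting system is proved by energy methods, in Sobolev spaces in the defocusing case \cite{Gr,AC} and in analytic spaces for both signs \cite{Ge,Th}. Those results hold on time intervals which stop short of the catastrophe. For nonintegrable $V$, the support for \eqref{conj} known to us is formal and numerical \cite{DGKM}.

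Here we prove \eqref{conj} for general $V$. Our assumptions bear only on the solution of the limiting system. They require that the catastrophe be a generic cusp located at the maximum of $c$, and that the solution be analytic beforehand in a strip which complex characteristics can only leave. The last condition holds automatically if the initial time is close enough to the catastrophe, independently of $\e$. The assumptions define an open set of analytic data. That set is nonempty as soon as $(\rho V'(\rho))'>0$ for some $\rho$, and in particular for all powers. We do not treat catastrophes away from the peak (see Remark 7.1), data with vacuum, or times beyond the first pole.

The method comes from the work of Ginibre and Velo on long range scattering \cite{GV}, which extends \cite{HKN}. There the unknown is replaced by an amplitude and a phase, and the resulting gauge freedom is fixed by a Hamilton-Jacobi equation. The auxiliary system so obtained loses derivatives, and the loss is compensated by exponential Fourier weights with a time dependent radius. A similar auxiliary system was used by Grenier \cite{Gr}. In \cite{GV} the loss has a small coefficient, so that constants do not matter. In our problem the radius must last until the catastrophe, and has to decrease at the characteristic speed and no faster. We obtain the sharp constant by combining the Hamilton-Jacobi gauge with Garabedian's remark that a holomorphic first order system is symmetric hyperbolic in $(\Re x,\Im x)$ \cite{Ga}. We then pass the catastrophe with the help of a compensating term in the energy, in the spirit of \cite{SK}.

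Section 2 explains the argument. Section 3 introduces the spaces, Section 4 describes the limiting solution for complex $x$, Section 5 constructs the asymptotic dynamics, and Section 6 solves the auxiliary system. We return to $\psi$ in Section 7, where the main result is Proposition 7.1.

We end this section with some notation. Functions of $x$ are $2\pi$-periodic, except for $\psi$ and the phases, and $\mathbb T=\mathbb R/2\pi\mathbb Z$. For complex $x$ we put $y=\Im x$ and $f^*(x)=\overline{f(\bar x)}$, and we call $f$ real if $f^*=f$. Powers are principal branches. We fix a conjugation invariant complex neighbourhood ${\cal O}$ of $\mathbb R$ where $c$ is holomorphic and does not vanish, and we put $\gamma=c'/c$. Thus $\gamma=1/2$ for the cubic equation and $\gamma=1$ for the quintic one. The letters $C$ and $\nu$ denote large and small positive constants, independent of $\e$ and $t$, which may change from line to line. Throughout the paper
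$$\ell=\e^{4/5},\qquad \tau=-t .$$

\section{Heuristics}

Let $Q(n)=\int_{n_0}^nc$. In terms of the Riemann invariants $p=Q+iv$ and $q=Q-iv$, the limiting system reads
\begin{equation}
p_t+\lambda p_x=0,\qquad q_t+\mu q_x=0,\qquad \lambda=v-ic,\quad \mu=v+ic. \label{riem}
\end{equation}
As functions of $(p,q)$, the speeds satisfy
\begin{equation}
\lambda_p=-\mu_q=-\tfrac i2(1+\gamma),\qquad \lambda_q=-\mu_p=\tfrac i2(1-\gamma). \label{dl}
\end{equation}
Before the catastrophe, $p$ has a square root branch point $X(t)\simeq ic_0\tau$, which descends to the real axis (compare \cite{CEHL}). Near that point \eqref{mad} reduces to $p_t+\lambda p_x=i\e^2(8c_0)^{-1}p_{xxx}$. In the frame of $X(t)$, the nonlinear and dispersive terms balance at distance $\ell$. The corresponding time scale $\ell^{1/2}$ is short, so that the profile should be stationary in that frame. This leads to the Painlev\'e equation. Formula \eqref{conj} describes what is seen on the real axis when the profile crosses it.

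In order to justify this we need an equation for which energy estimates in a strip are available. Let $(n^a,v^a)$ be a real approximate solution of \eqref{mad}, with residuals
\begin{equation}
R_1=n^a_t+v^an^a_x+v^a_x,\qquad R_2=v^a_t+v^av^a_x-c(n^a)^2n^a_x-\e^2\p_xP[n^a]. \label{res}
\end{equation}
We write $\psi=e^{(n+i\chi)/2}e^{i\varphi/\e}$, and we fix the gauge by
$$\varphi_t+\tfrac12\varphi_x^2=V(e^n)+\e^2P[n^a].$$
With $s=\varphi_x$, this gives the auxiliary system
\begin{equation}
\left\{\begin{array}{l}
n_t+sn_x+s_x=-\frac\e2(\chi_{xx}+n_x\chi_x),\\[1mm]
s_t+ss_x-c(n)^2n_x=\e^2\p_xP[n^a],\\[1mm]
\chi_t+s\chi_x=2\e(P[n]-P[n^a])-\frac\e4\chi_x^2 .
\end{array}\right. \label{aux}
\end{equation}
If $(n,s,\chi)$ solves \eqref{aux}, then $(n,s+\frac\e2\chi_x)$ solves \eqref{mad}, by direct substitution. Let $c^a=c(n^a)$, $\gamma^a=\gamma(n^a)$ and
$$n=n^a+N,\qquad s=v^a+c^aW,\qquad U=(N,W,\chi).$$
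Then \eqref{aux} is exactly
\begin{equation}
U_t+AU_x+EU=\tfrac\e2JU_{xx}+\cN(U)-R, \label{err}
\end{equation}
where $JU=(-\chi,0,N)$, $R=(R_1,R_2/c^a,0)$ and
\begin{align}
AU&=\big(v^aN+c^aW,\ v^aW-c^aN,\ v^a\chi\big),\nonumber\\
EU&=\big((1+\gamma^a)c^an^a_xW,\ [(1-\gamma^a)v^a_x+\gamma^aR_1]W-2\gamma^ac^an^a_xN,\ 0\big),\nonumber\\
\cN_1&=-c^aWN_x-\tfrac\e2(n^a_x+N_x)\chi_x,\label{coef}\\
\cN_2&=-W(c^aW)_x+(c^a)^{-1}\p_x\int_0^N\big(c(n^a+N')^2-c(n^a)^2\big)dN',\nonumber\\
\cN_3&=-c^aW\chi_x+\tfrac\e4(2n^a_xN_x+N_x^2-\chi_x^2).\nonumber
\end{align}
The second order term in \eqref{err} is skew on every horizontal line. The matrix $A$ is normal even for complex $x$. Indeed it is diagonal in the variables
\begin{equation}
u_1=N+iW,\quad u_2=N-iW,\quad\chi,\qquad |U|^2=\tfrac12|u_1|^2+\tfrac12|u_2|^2+|\chi|^2, \label{diag}
\end{equation}
with entries $\lambda^a=v^a-ic^a$, $\mu^a=v^a+ic^a$ and $v^a$. The loss of derivatives is therefore compensated as soon as the edges of the strip move faster than the characteristics.

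We shall keep the upper edge at a distance of order $\tau^2+\ell$ from $X(t)$. Two difficulties remain. First, $E$ is then of size $1/\tau$, which is not integrable. However its singular action on $u_1$ is cancelled by the divergence of the characteristic field, while $u_2$ and $\chi$ leave the strip quickly. Second, for $\tau\lesssim\ell^{1/2}$ the edge is no longer fast enough for $u_1$. At that stage we use the dispersion, which couples $u_1$ to $\chi$.

In more detail, the branch point is constructed in Lemma 4.1 and the strip in Lemma 4.2. The Painlev\'e profile is inserted in Section 5, and the residuals are estimated in Lemma 5.1. The two difficulties are dealt with in Lemma 6.1, and the nonlinear problem in Propositions 6.1 and 6.2. The Appendix shows that the assumptions are open and can be satisfied.

\section{Analytic spaces and preliminary estimates}

For $f=\sum f_ke^{ikx}$ holomorphic in $|y|<h$, we define
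\begin{align*}
|f|_y^2&=\int_0^{2\pi}|f(x+iy)|^2dx=2\pi\sum e^{-2ky}|f_k|^2,\\
\|f\|^2&=\int_{-h}^h|f|_y^2\,dy=2\pi\sum k^{-1}\sinh(2hk)|f_k|^2,\\
\|f\|_\p^2&=|f|_h^2+|f|_{-h}^2=4\pi\sum\cosh(2hk)|f_k|^2 .
\end{align*}
The scalar products are $\langle\cdot,\cdot\rangle$ and $\langle\cdot,\cdot\rangle_\p$. Real Fourier multipliers are self-adjoint for both. If $h$ depends on time and $f$ does not, then $\p_t\|f\|^2=h'\|f\|_\p^2$. Since $\|\cdot\|_\p$ is stronger than $\|\cdot\|$ by half a derivative, this is the analogue of the basic relation (3.12) of \cite{GV}. For $0<\delta\le1$ we also put
$$[f]_\delta=\|f\|+\delta^5\|\p_x^5f\| .$$

\noi{\bf Lemma 3.1.} {\it The following estimates hold:
\begin{align}
&|f|_y^2\le|f|_h^2+(2h)^{-1}\|f\|^2\qquad(0\le y\le h),\label{b1}\\
&0\le\|f\|_\p^2-2\big\||\p_x|^{1/2}f\big\|^2\le h^{-1}\|f\|^2,\label{b2}\\
&\|\p_x^5f\|^2\le\varrho\,\|\p_x^5f\|_\p^2+\varrho^{-10}\|f\|^2\qquad(\varrho>0).\label{b3}
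\end{align}
If $\delta\le Ch$, then
\begin{equation}
\|\p_x^jf\|\le C\delta^{-j}[f]_\delta\quad(j\le5),\qquad \sup_{|y|<h}|\p_x^jf|\le C\delta^{-1-j}[f]_\delta\quad(j\le3).\label{b4}
\end{equation}}

\noi{\bf Proof.} We have $|f|_0^2\le(2h)^{-1}\|f\|^2$. Then \eqref{b1} follows from $e^{-2ky}\le1+e^{-2kh}$, and \eqref{b2} from $0\le\cosh a-\sinh|a|\le1$. For \eqref{b3} we split the sum at $|k|=1/\varrho$ and use \eqref{b2}. The first part of \eqref{b4} is obvious. Finally $e^{2h|k|}\le C(|k|+h^{-1})k^{-1}\sinh(2hk)$, so that by the Schwarz inequality
$$\Big(\sum e^{h|k|}|f_k|\Big)^2\le C\|(1-\delta^2\p_x^2)f\|^2\sum\frac{|k|+h^{-1}}{(1+\delta^2k^2)^2}\le C\delta^{-2}\|(1-\delta^2\p_x^2)f\|^2 .$$
We apply this to $\p_x^jf$.\sq

\noi{\bf Lemma 3.2.} {\it Let the scalar functions $f,\omega$, the vector $U$ and the matrix $B$ be holomorphic near $|y|\le h$. Then
\begin{align}
h'\|f\|_\p^2-2\Re\langle\omega f_x,f\rangle={}&2\iint\Re\omega_x\,|f|^2-\int_{y=h}(\Im\omega-h')|f|^2\nonumber\\
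&-\int_{y=-h}(-\Im\omega-h')|f|^2,\label{flux}
\end{align}
\begin{equation}
|\Re\langle BU_x,U\rangle|\le C\sup|B|\ \|U\|_\p^2+C\sup|B_x|\ \|U\|^2.\label{mat}
\end{equation}}

\noi{\bf Proof.} Write $B=B_1+iB_2$ with Hermitian $B_1,B_2$. By the Cauchy-Riemann equations, $BU_x=B_1\p_{\Re x}U+B_2\p_yU$, and integration by parts gives \eqref{mat}. In the scalar case the field $(\Re\omega,\Im\omega)$ has divergence $2\Re\omega_x$, which gives \eqref{flux}.\sq

\section{The limiting system in the complex domain}

From now on $(n,v)$ is a real solution of the limiting system, continuous on $[t_0,0]\times\mathbb T$ and analytic near every point of that set except the origin. By Galilean invariance we take $v(0,0)=0$. We denote by $n_0,c_0,\gamma_0$ the values of $n,c,\gamma$ at the origin, and we put $\zeta=ix-c_0t$. The symbol $O_j$ stands for a holomorphic function of $(p,q)$ vanishing to order $j$ at $(0,0)$. We make the following assumptions.

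\medskip
\noi{\bf(H1)} Near the origin $x=\cX(p,q)$ and $t=\cT(p,q)$, where $\cX$ and $\cT$ are holomorphic near $(0,0)$, and for some complex $b\ne0$
$$i\cX-c_0\cT=p^2/b^2+O_3,\qquad p=-b\,\zeta^{1/2}(1+o(1)).$$

\noi{\bf(H2)} $c(n(0,x))<c_0$ for $x\ne0$, $\gamma_0>0$, $\theta\equiv|\arg b|<\pi/4$, and
\begin{equation}
(\gamma_0+1)\cos(\theta+\pi/4)>(\gamma_0-1)\sin\theta.\label{ang}
\end{equation}

Assumption (H1) is the generic elliptic umbilic catastrophe of \cite{DGK,DGKM}. The condition $\theta<\pi/4$ means that $n(0,x)\simeq n_0-a_\pm|x|^{1/2}$ as $x\to\pm0$, with both $a_\pm>0$. Condition \eqref{ang} is then automatic if $\gamma_0\le1$ or if $b$ is real, as it is for even solutions.

Differentiating $x=\cX$ and $t=\cT$ and using \eqref{riem} and \eqref{dl}, we obtain the hodograph equations
\begin{equation}
\cX_p=\mu\cT_p,\qquad\cX_q=\lambda\cT_q,\qquad\cT_{pq}+\frac{1+\gamma}{4c}(\cT_p+\cT_q)=0,\label{hod}
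\end{equation}
the last of which is the compatibility condition of the first two, and
\begin{equation}
\cT_p\,p_x=-\cT_q\,q_x=(2ic)^{-1}.\label{px}
\end{equation}

Given a point $X(t)$ with $\sigma=\Im X>0$, we put, for $|\Re x|\le\pi$,
$$w=i(x-X),\qquad z=1-e^{-w},\qquad r=(\tau+|x|)^{1/2}.$$
Thus $w^*=2\sigma-w$. The function $z$ is a periodic substitute for $w$, with $\Re z>0$ for $y<\sigma$ and $z_x=i(1-z)$. In the estimates \eqref{s1}, \eqref{s2} and in Section 5, a relation $f=O(g)$ at a point $x$ means that $f$ is holomorphic and bounded by $Cg(x)$ in the disc with centre $x$ and radius $\nu|z|$. By the Cauchy inequalities, such relations may be differentiated, each derivative costing a factor $|z|^{-1}$.

\medskip
\noi{\bf Lemma 4.1.} {\it Assume (H1). For small $\tau>0$ there is an analytic function $X(t)$, with $X=ic_0\tau+O(\tau^{3/2})$ and $X'=-ic_0+O(\tau^{1/2})$, such that $(p,q)$ extends holomorphically to $|y|<\sigma(t)$. For $0\le y<\sigma$,
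\begin{equation}
p=-bz^{1/2}+O(r^2),\quad q=O(r),\quad p_x=-\frac{ib}{2z^{1/2}}(1+O(r)),\quad q_x=O(r^{-1}),\label{s1}
\end{equation}
\begin{equation}
\lambda-X'=\frac i2\Big\{(1+\gamma_0)\,b\sqrt w-(1-\gamma_0)\,\bar b\big(\sqrt{2\sigma-w}-\sqrt{2\sigma}\big)\Big\}+O(r|w|^{1/2}).\label{s2}
\end{equation}}

\noi{\bf Proof.} Away from the origin $r$ and $|z|$ are of order one, and everything follows from analyticity. Near the origin let $f=-p/b$ and $g=-q/\bar b$. We have to solve
\begin{equation}
\zeta=f^2+O_3,\qquad\zeta^*=g^2+O_3,\qquad\hbox{where }\ \zeta+\zeta^*=2c_0\tau.\label{fg}
\end{equation}

Suppose first that $|\zeta|,|\zeta^*|\ge c_0\tau/2$ and $|\arg\zeta|,|\arg\zeta^*|\le7\pi/8$. Both moduli are then comparable with $r^2$. After division of $f$ and $g$ by $r$, the implicit function theorem gives a locally unique holomorphic solution
$$f=\zeta^{1/2}+O(r^2),\qquad g=(\zeta^*)^{1/2}+O(r^2).$$
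By (H1) it is the given solution for real $x$.

Suppose next that $|\zeta|\le c_0\tau$. On the disc $|f|^2\le3c_0\tau/2$, the same scaling allows us to solve the sum of the equations \eqref{fg} for $g=(2c_0\tau-f^2)^{1/2}+O(\tau)$. The first equation becomes $\zeta=f^2+O(\tau^{3/2})$, with a remainder holomorphic in $f$. On a slightly smaller disc this function has exactly one critical point $f_1=O(\tau)$, with critical value $\zeta_1=O(\tau^{3/2})$, and
$$\zeta-\zeta_1=(f-f_1)^2(1+O(\tau^{1/2})).$$
We define $X$ by $iX-c_0t=\zeta_1$, so that $\zeta-\zeta_1=w$. Then $f=f_1+\phi(\sqrt w)$, where $\phi$ is holomorphic, $\phi(0)=0$ and $\phi'=1+O(\tau^{1/2})$. This solution agrees with the previous one on the overlap, by local uniqueness. The region $|\zeta^*|\le c_0\tau$ is treated by symmetry.

We have thus extended $(p,q)$ near the origin to the set $|\arg w|,|\arg w^*|<3\pi/4$, which contains the required discs. The estimates of $p$ and $q$ follow, as does that of $p_x$ in the second region. We have $\cT_p=-p/(c_0b^2)+O_2$ and $\cT_q=-q/(c_0\bar b^2)+O_2$. Hence \eqref{px} gives the estimate of $p_x$ in the first region, and gives in both regions
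\begin{equation}
q_x=\tfrac i2\,\bar b\,(w^*)^{-1/2}(1+O(r)).\label{qx}
\end{equation}
At $x=X$ we have $\cT_p=0$ by \eqref{px}, and therefore $\cX_p=0$. Differentiating $X=\cX$ and $t=\cT$ along the branch point, we find $X'=\cX_q/\cT_q=\lambda(t,X)$. Finally we integrate $\lambda_x=\lambda_pp_x+\lambda_qq_x$ on the segment from $X$ to $x$, using \eqref{dl}, \eqref{s1} and \eqref{qx}. This gives \eqref{s2}.\sq

\noi{\bf Definition 4.1.} A positive ${\cal C}^1$ function $h$ on an interval of $[t_0,0)$ is {\it admissible} if $(n,v)$ extends analytically to a neighbourhood of the set $|y|\le h(t)$, with $n\in{\cal O}$, and if
$$\Im v-|\Re c|>h'(t)\qquad\hbox{on }\ y=h(t).$$

Under (H2) the number
$$\nu_0=|b|\min\Big\{\gamma_0\cos(\theta+\tfrac\pi4),\ \tfrac{\gamma_0+1}2\cos(\theta+\tfrac\pi4)-\tfrac{\gamma_0-1}2\sin\theta\Big\}$$
is positive.

\medskip
\noi{\bf Lemma 4.2.} {\it Assume (H1) and (H2), and let $0<\eta<(\nu_0/6)^2$. Then $h_0=\sigma-\eta\tau^2$ is admissible for small $\tau$, and
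\begin{equation}
\Im\lambda-h_0'\ge\eta\tau\qquad\hbox{on }\ y=h_0(t).\label{marg}
\end{equation}}

\noi{\bf Proof.} Since $\Re c>0$ for small $\tau$, it suffices to prove \eqref{marg}. On the line in question $w=\eta\tau^2+i\omega$ with real $\omega$. Replacing $w$ by $i\omega$ in the second term of \eqref{s2} makes an error at most $C\eta\tau^{3/2}\le Cr|w|^{1/2}$. Hence$$\Im\lambda-\sigma'\ge\tfrac{1+\gamma_0}2\Re(b\sqrt w)-\tfrac{1-\gamma_0}2\Re(bd)-Cr|w|^{1/2},\qquad d=\frac{i\omega}{\sqrt{2\sigma+i\omega}+\sqrt{2\sigma}} .$$
We have $|d|\le|\omega|^{1/2}$, and $\pm\arg d\in[\pi/4,\pi/2]$ for $\pm\omega>0$. Therefore
$$-|b|\,|w|^{1/2}\sin\theta\le\Re(bd)\le\Re(b\sqrt{i\omega})\le\Re(b\sqrt w).$$
The last inequality holds because $\Re(b/\sqrt w)>0$ in the right half plane. Moreover $\Re(b\sqrt w)\ge|b|\,|w|^{1/2}\cos(\theta+\pi/4)$. We use the upper bound on $\Re(bd)$ if $\gamma_0\le1$ and the lower bound otherwise. For $r$ small we obtain
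$$\Im\lambda-\sigma'\ge\tfrac12\nu_0|w|^{1/2}\ge\tfrac12\nu_0\sqrt\eta\,\tau\ge3\eta\tau .$$
Since $h_0'=\sigma'+2\eta\tau$, this proves \eqref{marg} near the origin. Elsewhere $\Im\lambda-h_0'$ tends uniformly to $c_0-c(n(0,\Re x))\ge\nu$ as $\tau\to0$.\sq

Our last assumption concerns the initial time.

\medskip
\noi{\bf(H3)} There is an admissible function $h_0$ on $[t_0,0)$ which equals $\sigma-\eta\tau^2$ near $t=0$, for some $\eta$ as in Lemma 4.2.
\medskip

By that lemma, (H3) follows from (H1) and (H2) when $t_0$ is close enough to $0$. Let ${\cal A}_H$ be the Banach space of pairs of real bounded holomorphic periodic functions in $|y|<H$. The next result is proved in the Appendix.

\medskip
\noi{\bf Proposition 4.1.} {\it (1) Let $(n,v)$ satisfy (H1)--(H3), with $(n,v)(t_0)\in{\cal A}_H$ and $H>h_0(t_0)$. Then all data near $(n,v)(t_0)$ in ${\cal A}_H$ generate solutions which satisfy (H1)--(H3), after a translation and a Galilean transformation.

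(2) If $\gamma$ is positive somewhere, there are solutions satisfying (H1)--(H3).}
\medskip

Since $h_0<\sigma$ near $t=0$, the branch point need not be present in the data. In particular the open set so obtained contains trigonometric polynomials.

\section{The asymptotic dynamics}

We use two known facts. The equation $\Omega''=6\Omega^2-\xi$ has a unique solution, meromorphic in $\mathbb C$, such that
\begin{equation}
\Omega(\xi)=-(\xi/6)^{1/2}+O(|\xi|^{-2})\label{tri}
\end{equation}
at infinity, uniformly in closed subsectors of $|\arg\xi|<4\pi/5$ \cite{Bo,JK}. That solution has no pole in the closed sector $|\arg\xi|\le4\pi/5$, origin included \cite{CHT}. We define
\begin{equation}
\kappa=\big(\sqrt{2/3}\,(1+\gamma_0)\,c_0\,b\big)^{2/5},\qquad T_*=\inf\{-c_0^{-1}\Re(\xi/\kappa):\ \xi\hbox{ a pole of }\Omega\}.\label{kap}
\end{equation}
Since $|\arg\kappa|<\pi/10$, every half plane $\Re(\xi/\kappa)\ge-C$ contains only finitely many poles, and $T_*>0$. The time $T_*\ell$ is the first one at which the right hand side of \eqref{conj} is singular for some real $x$.

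We fix $0\le T<M<T_*$. We shall approximate the solution of \eqref{mad} at time $t+M\ell$ in terms of the limiting solution at time $t$. In this way we can pass the catastrophe while using the limiting solution only where it is regular. We take $t_1<0$ close to $0$, independent of $\e$, and we put
\begin{equation}
I=[t_1-M\ell,(T-M)\ell],\qquad h=h_0-\tfrac12c_0(M-T)\ell,\qquad\delta=\tau^2+\ell.\label{dom}
\end{equation}
For $t\in I$ and $0\le y\le h$ we have
\begin{equation}
h\ge c_0\tau/3\ge\nu\delta,\qquad\nu\delta\le\sigma-y\le C|z|\le Cr^2,\qquad\nu r^2\le|z^*|\le Cr^2.\label{geo}
\end{equation}

Let $Z_1=c_0M$ and $Y(Z)=-(6/\kappa)^{1/2}\,\Omega(\kappa(Z-Z_1))$. Then
\begin{equation}
Y''+2(1+\gamma_0)bc_0\,(Y^2-Z+Z_1)=0.\label{ode}
\end{equation}
Since $M<T_*$, $Y$ is holomorphic in a sector $|\arg Z|\le\pi/2+\nu$. We define $Y_1$ and $Y_2$ by
$$Y=Z^{1/2}+Y_1,\qquad Y_1=-\tfrac12Z_1Z^{-1/2}+Y_2 .$$
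By \eqref{tri}, $|Y_2|\le C|Z|^{-3/2}$ in that sector for $|Z|\ge\nu$. These functions will always be evaluated at $Z=z/\ell$. We put
\begin{equation}
\Gamma=-b\ell^{1/2}Y_2,\qquad\Theta=-\frac{b\ell}{16c_0^2}Y'',\qquad\varpi=M\ell p_t+\Gamma+\Theta^*.\label{corr}
\end{equation}
We define $(n^a,v^a)$ as the real pair with Riemann invariants $p^a=p+\varpi$ and $q^a=q+\varpi^*$.

\medskip
\noi{\bf Lemma 5.1.} {\it For small $\e$, $t\in I$ and $0\le y\le h$,
\begin{equation}
\varpi,\ \varpi^*=O(\ell^{1/2}),\qquad p^a_x=O(|z|^{-1/2}),\qquad q^a_x=O(r^{-1}),\qquad R=O(1).\label{a1}
\end{equation}
Furthermore $[R(t)]_\delta\le\cR(t)$, where
\begin{equation}
\int_I\cR(t)\,dt\le C\ell^{7/4}.\label{a2}
\end{equation}}

\noi{\bf Proof.} From Lemma 4.1, \eqref{geo} and $p_t=-\lambda p_x$ we obtain
\begin{equation}
\begin{array}{c}
\Gamma,\ \ell^{-1/2}\Theta=O(\ell^2|z|^{-3/2}),\qquad\Gamma^*,\ \ell^{-1/2}\Theta^*=O(\ell^2r^{-3}),\\[1mm]
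\varpi=-b\ell^{1/2}Y_1+O(\ell r|z|^{-1/2})=O(\ell|z|^{-1/2}),\qquad\varpi^*=O(\ell r^{-1}).
\end{array}\label{sizes}
\end{equation}
This proves \eqref{a1}, except for the bound on $R$. We claim that
\begin{equation}
R=O(\cG),\qquad\cG=\ell^2|z|^{-2}\big(r+|z|^{1/2}r^{-1}\big).\label{claim}
\end{equation}
Note that $\cG\le C$ and that $\cG$ dominates $\ell^2r^{-4}$. By \eqref{res},
\begin{equation}
\begin{array}{l}
c^aR_1+iR_2=p^a_t+\lambda^ap^a_x-i\e^2\p_xP[n^a],\\[1mm]
c^aR_1-iR_2=q^a_t+\mu^aq^a_x+i\e^2\p_xP[n^a].
\end{array}\label{two}
\end{equation}

\noi\underline{The dispersive term}. By \eqref{s1} and \eqref{sizes},
$$n^a_x=\frac{p^a_x+q^a_x}{2c^a}=-\frac{ib}{2c_0}\ell^{-1/2}Y'+O\big(r|z|^{-1/2}+r^{-1}\big).$$
We differentiate twice, and we use $\e^2=\ell^{5/2}$ and $n^a_xn^a_{xx}=O(|z|^{-2})$. We find
\begin{equation}
-i\e^2\p_xP[n^a]=\frac b{8c_0}Y'''+O(\cG).\label{disp}
\end{equation}

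\noi\underline{The first equation}. Let $D=\p_t+\lambda\p_x$. The pair $(p_t,q_t)$ solves the linearization of \eqref{riem}. Taylor's formula therefore gives
\begin{align*}
p^a_t+\lambda^ap^a_x={}&D(\Gamma+\Theta^*)+\{\lambda_p(\Gamma+\Theta^*)+\lambda_q(\Gamma^*+\Theta)\}p_x\\
&+(\lambda_p\varpi+\lambda_q\varpi^*)\varpi_x+O(\ell^2|z|^{-1})\,p^a_x .
\end{align*}
We have $D\Theta^*=O(\ell^{5/2}r^{-5})$. By this and \eqref{sizes}, all terms are $O(\cG)$ except $D\Gamma$, $\lambda_p\Gamma p_x$ and $\lambda_p\varpi\varpi_x$. By \eqref{s2},
$$Dz=(\lambda-X')z_x=-\tfrac12(1+\gamma_0)\,b\,z^{1/2}\big(1+O(r+|z|^{1/2}r^{-1})\big).$$
Up to $O(\cG)$, the sum of those three terms is thus
$$\frac{1+\gamma_0}2\,b^2\Big(Z^{1/2}Y_2'+\frac{Y_2}{2Z^{1/2}}+Y_1Y_1'\Big)=\frac{1+\gamma_0}4\,b^2\,(Y^2-Z+Z_1)'.$$
By \eqref{ode}, it cancels the main term of \eqref{disp}.

\noi\underline{The second equation}. With $\widetilde D=\p_t+\mu\p_x$, we have in the same way
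\begin{align*}
q^a_t+\mu^aq^a_x={}&\widetilde D(\Gamma^*+\Theta)+\{\mu_p(\Gamma+\Theta^*)+\mu_q(\Gamma^*+\Theta)\}q_x\\
&+(\mu_p\varpi+\mu_q\varpi^*)\varpi^*_x+O(\ell^2|z|^{-1})\,q^a_x .
\end{align*}
All terms but the first are $O(\ell^2|z|^{-3/2}r^{-1})$. Next $\widetilde Dz^*=O(r)$, so that $\widetilde D\Gamma^*=O(\ell^2r^{-4})$. Finally $\widetilde Dz=-2c_0+O(r)$, so that $\widetilde D\Theta=b(8c_0)^{-1}Y'''+O(\cG)$. This cancels the dispersive term in the second line of \eqref{two}, and \eqref{claim} is proved.

We now integrate $\cG^2$ over $0\le y\le h$, where $|z|\ge\nu\delta$ and $\tau\le r^2\le C(\tau+|z|)$. The lower half of the strip gives the same contribution, since $R$ is real. We obtain
$$[R]_\delta\le\cR\equiv C\ell^2\big(\tau^{1/2}\delta^{-1}+(\tau\delta)^{-1/2}\big).$$
The change of variable $\tau\to\ell^{1/2}\tau$ yields \eqref{a2}.\sq

On the line $y=h$, the function $\lambda^a$ differs by at most $C\ell^{1/2}$ from the value of $\lambda$ at the point above it on $y=h_0$. Moreover $|\Im v^a|+|h'+c_0|\le C\tau^{1/2}$. With \eqref{marg}, we obtain for some $C_1>0$
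\begin{equation}
\Im\lambda^a-h'\ge\eta\tau-C_1\ell^{1/2},\qquad\Im\mu^a-h'\ge\Im v^a-h'\ge c_0/2\qquad\hbox{on }\ y=h.\label{speeds}
\end{equation}

\section{Cauchy problem for the auxiliary system}

Let $\Pi$ be the projection on the Fourier modes $|k|\le k_0$. All estimates will be uniform in $k_0$. We begin with the linear estimate, in the setting of Section 5.

\medskip
\noi{\bf Lemma 6.1.} {\it Let $B$ be a holomorphic matrix with $|B|+\delta|B_x|\le C\ell^{5/8}$ for $|y|\le h$. For small $\e$ there is a time dependent quadratic form $\cE$, with $\frac12\|U\|^2\le\cE(U)\le2\|U\|^2$, such that every solution $U=\Pi U$ of
$$U_t=\Pi\big(-(A+B)U_x-EU+\tfrac\e2JU_{xx}+F\big)$$
satisfies in $I$
\begin{equation}
\p_t\cE(U)+\nu\delta^{1/2}\|U\|_\p^2\le a\,\cE(U)+C\|F\|\,\|U\|,\label{lin}
\end{equation}
where $a=C(\tau^{-2/3}+\ell^{1/2}\delta^{-1})$. In particular $\int_Ia\le C$.}
\medskip

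\noi{\bf Proof.} The derivative $U_t$ will only be paired with functions in the range of $\Pi$, so that $\Pi$ can be omitted.

\noi\underline{Step 1}. The norm. In the variables \eqref{diag}, we split the boundary norm into a slow and a fast part,
$${\cal S}=|u_1|_h^2+|u_2|_{-h}^2,\qquad{\cal F}=|u_2|_h^2+|u_1|_{-h}^2+\|\chi\|_\p^2 .$$
The term with $J$ does not contribute to $\p_t\|U\|^2$, and the term with $B$ is estimated by \eqref{mat}. We apply \eqref{flux} to $u_1$, $u_2$ and $\chi$. By \eqref{speeds} and reality of $(n^a,v^a)$, the boundary terms are at most
$$-\tfrac12(\eta\tau-C_1\ell^{1/2}){\cal S}-\tfrac14c_0{\cal F}.$$

We next consider the volume terms for $y\ge0$. Those for $y\le0$ are treated by exchanging $u_1$ and $u_2$. We substitute $c^an^a_x=(p^a_x+q^a_x)/2$ and $v^a_x=(p^a_x-q^a_x)/2i$ in \eqref{coef}. The diagonal entry of $E$ which corresponds to $u_1$ is
$$E_{11}=-\tfrac i2(1+\gamma^a)p^a_x-i\gamma^aq^a_x+\tfrac12\gamma^aR_1 .$$
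The coefficient of $|u_1|^2$ in the volume terms is $\Re(\lambda^a_x-E_{11})$. By \eqref{dl} the singular quantity $p^a_x$ drops out of it, and by \eqref{a1} it is bounded by $C\tau^{-1/2}$. All the other terms are bounded by $C|z|^{-1/2}|U|(|u_2|+|\chi|)$. By \eqref{geo} and \eqref{b1},
$$\iint_{y\ge0}\frac{|u_2|^2+|\chi|^2}{|z|}\le C\big({\cal F}+h^{-1}\|U\|^2\big)\int_0^h\frac{dy}{\sigma-y}\le C|\log\tau|\,\big({\cal F}+\tau^{-1}\|U\|^2\big).$$
By the Schwarz inequality, the volume terms are therefore at most $c_0{\cal F}/8+C\tau^{-2/3}\|U\|^2$. Altogether
\begin{equation}
\p_t\|U\|^2+\tfrac12(\eta\tau-C_1\ell^{1/2}){\cal S}+\tfrac18c_0{\cal F}\le C\ell^{5/8}\|U\|_\p^2+a\|U\|^2+2\|F\|\,\|U\|.\label{e1}
\end{equation}

\noi\underline{Step 2}. The compensating term. Let $\Lambda=(1+\ell|\p_x|)^{-1}$ and ${\cal I}=\ell^{1/4}\Re\langle\Lambda N,\chi\rangle$. The contribution of $J$ to $\p_t{\cal I}$ is
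$$\tfrac12\ell^{3/2}\big(\langle|\p_x|^2\Lambda\chi,\chi\rangle-\langle|\p_x|^2\Lambda N,N\rangle\big).$$
We have $0\le|k|-\ell k^2(1+\ell|k|)^{-1}\le\ell^{-1}$ and $h\ge\nu\ell$. By \eqref{b2}, that contribution is at most
$$\tfrac14\ell^{1/2}\big(\|\chi\|_\p^2-\|N\|_\p^2\big)+C\ell^{-1/2}\|U\|^2 .$$
Again by \eqref{b2}, for all $f$ and $g$,
$$|\langle\Lambda f_x,g\rangle|=|\langle\Lambda f,g_x\rangle|\le\ell^{-1/2}\|f\|\,\|g\|_\p,\qquad\|\Lambda f\|_\p\le C\ell^{-1/2}\|f\| .$$
We write $AU_x=(AU)_x-A_xU$. We apply the first inequality to $(f,g)=(v^aN+c^aW,\chi)$ and to $(f,g)=(N,v^a\chi)$, and the second one to the term $h'\langle\Lambda N,\chi\rangle_\p$. Thus $(AU)_x$ and the motion of the boundary contribute at most $C\ell^{-1/4}\|U\|\,\|\chi\|_\p$. The matrices $A_x$, $E$ and $B_x$ are bounded by $C\ell^{-1/2}$, and $\|\Lambda(BU)_x\|\le C\ell^{-3/8}\|U\|$. Finally $\|N\|_\p^2\ge{\cal S}/8-{\cal F}/4$, because $2N=u_1+u_2$. Therefore
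\begin{equation}
\p_t{\cal I}+\tfrac1{32}\ell^{1/2}{\cal S}\le\ell^{1/2}{\cal F}+C\ell^{-1/4}\|U\|{\cal F}^{1/2}+C\ell^{-1/2}\|U\|^2+C\|F\|\,\|U\|.\label{e2}
\end{equation}

\noi\underline{Step 3}. Let $\vartheta(t)\in[0,1]$ be equal to $1$ for $\eta\tau\le4C_1\ell^{1/2}$ and to $0$ for $\eta\tau\ge8C_1\ell^{1/2}$, with $|\vartheta'|\le C\ell^{-1/2}$. We put
$$\cE(U)=\|U\|^2+32C_1\vartheta\,{\cal I}.$$
Since $|{\cal I}|\le\ell^{1/4}\|U\|^2$, this form has the required size. We add \eqref{e1} and $32C_1\vartheta$ times \eqref{e2}. The coefficient of ${\cal S}$ on the left is
$$\tfrac12(\eta\tau-C_1\ell^{1/2})+C_1\vartheta\ell^{1/2}\ge\nu\delta^{1/2}.$$
On the support of $\vartheta$ we have $\ell^{-1/2}\le C\ell^{1/2}\delta^{-1}$. Hence the first three terms on the right of \eqref{e2}, and the term with $\vartheta'$, contribute at most $c_0{\cal F}/16+a\|U\|^2$. Finally $\ell^{5/8}\le\ell^{1/8}\delta^{1/2}$, so that the first term on the right of \eqref{e1} is absorbed for small $\e$.\sq

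\noi{\bf Proposition 6.1.} {\it Assume (H1) and (H2). Let $U$ be prescribed at time $t_1-M\ell$, real and with $[U]_\delta\le C\ell^{7/4}$. Then for small $\e$, \eqref{err} has a real solution in $I$ with those data, holomorphic in $|y|<h(t)$, and
\begin{equation}
[U(t)]_\delta\le C\ell^{7/4}\qquad(t\in I).\label{main}
\end{equation}}

\noi{\bf Proof.} We apply $\Pi$ to the data and to \eqref{err}, thereby obtaining an ordinary differential equation which preserves reality. We prove \eqref{main} for its solution as long as
\begin{equation}
[U]_\delta\le\ell^{13/8}.\label{boot}
\end{equation}
For small $\e$, \eqref{main} improves on \eqref{boot}, so that both then hold in the whole of $I$.

By \eqref{a1}, the $j$-th derivatives of $n^a_x$, $v^a_x$ and $E$ are bounded by $C\delta^{-1/2-j}$. From \eqref{coef}, \eqref{b4} and $\e\le\delta$, we obtain
$$\|\cN(U)\|\le C\delta^{-2}[U]_\delta^2+C\e\delta^{-3/2}[U]_\delta\le C\ell^{13/4}\delta^{-2}+C\ell^{23/8}\delta^{-3/2}.$$
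The integral of this over $I$ is at most $C\ell^{7/4}$. Lemma 6.1 with $B=0$, together with \eqref{a2}, gives
\begin{equation}
\|U\|\le C\ell^{7/4}.\label{low}
\end{equation}

We next differentiate the equation five times and put $U_5=\p_x^5U$. We write the terms of $\p_x^5\cN$ which contain $\p_x^6U$ as $-B\p_xU_5$. By \eqref{coef} and \eqref{b4},
$$|B|+\delta|B_x|\le C\delta^{-1}[U]_\delta+C\e\delta^{-1/2}\le C\ell^{5/8}.$$
Every other term of $\p_x^5\cN$ contains at most one derivative of $U$ of order greater than three. By \eqref{b4} its norm is at most $C\ell^{5/8}\delta^{-6}[U]_\delta\le C\delta^{-11/2}[U]_\delta$. The commutators of $\p_x^5$ with $A\p_x$ and $E$ satisfy the last bound as well. Lemma 6.1 then yields, for $\cE_5=\cE(U_5)$,
$$\p_t\cE_5+\nu\delta^{1/2}\|U_5\|_\p^2\le a\cE_5+C\delta^{-1/2}\|U_5\|^2+C\delta^{-21/2}\|U\|^2+C\delta^{-5}\cR\,\cE_5^{1/2}.$$
We absorb the second term on the right by means of \eqref{b3}, taking for $\varrho$ a small multiple of $\delta$. With \eqref{low}, this gives
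$$\p_t\cE_5\le a\cE_5+C\ell^{7/2}\delta^{-21/2}+C\delta^{-5}\cR\,\cE_5^{1/2}.$$
Now $\delta$ decreases with $t$, and the integral of $\delta^{-21/2}$ up to time $t$ is at most $C\delta(t)^{-10}$. By \eqref{a2} and Gronwall's inequality, $\cE_5(t)\le C\ell^{7/2}\delta(t)^{-10}$. This proves \eqref{main}.

It remains to let $k_0\to\infty$ for fixed $\e$. Since $h\ge\nu\ell$, all space derivatives of $U$ are bounded on the real axis uniformly in $k_0$. By the equation, so are those of $U_t$. A subsequence converges to a smooth solution of \eqref{err}, which satisfies \eqref{main} by Fatou's lemma.\sq

The time before $t_1$ is covered by a simpler version of the same argument.

\medskip
\noi{\bf Proposition 6.2.} {\it Let $h_0$ be admissible on $[t_0,t_1]$, where $t_1<0$, and let $H>h_0(t_0)$. Let $\e\ge0$ and $\e_1\ge0$ be small, and consider data at time $t_0$ whose difference from $(n,v)(t_0)$ has norm at most $\e_1$ in ${\cal A}_H$. Then \eqref{mad} has a solution on $[t_0,t_1]$ with those data, which differs from $(n,v)$ by at most $C(\e^2+\e_1)$ in $|y|\le h_0(t)+\nu$.}
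\medskip

\noi{\bf Proof.} By compactness, $h=h_0+2\nu$ is admissible for small $\nu$. We use that width, $(n^a,v^a)=(n,v)$, $\chi(t_0)=0$ and $\delta=1$. The coefficients of \eqref{err} are then bounded with their derivatives, and $[R]_1\le C\e^2$. By admissibility, the boundary terms of \eqref{flux} for $u_1,u_2,\chi$ add up to at most $-\nu\|U\|_\p^2$, and likewise for $U_5$. The matrix $B$ of the previous proof satisfies $|B|+|B_x|\le C(\e+[U]_1)$. Its boundary term in \eqref{mat} is therefore absorbed as long as $[U]_1$ is small. Thus $\cE=\|U\|^2+\|U_5\|^2$ satisfies $\p_t\cE\le C\cE+C\e^4$. We conclude by Gronwall's inequality, the same limiting procedure, and \eqref{b4}.\sq

\section{Asymptotics and universality for $\psi$}

We now return to \eqref{nls} and state the main result. By Proposition 4.1, it applies to a nonempty open set of analytic data whenever $\gamma$ is positive somewhere.

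\medskip
\noi{\bf Proposition 7.1.} {\it Let $V$ be real analytic with $V'>0$. Let $(n,v)$ be a solution of the limiting system satisfying (H1)--(H3), and define $\kappa$ and $T_*>0$ by \eqref{kap}. Let $\psi^\e$ be the solution of \eqref{nls} with
$$\psi^\e(t_0,x)=\exp\Big(\frac12n(t_0,x)+\frac i\e\int_0^xv(t_0,x')\,dx'\Big),$$
and let $n^\e=\log|\psi^\e|^2$ and $v^\e=\e\,\Im(\psi^\e_x/\psi^\e)$. Let $0\le T<T_*$ and $K>0$. Then for small $\e$:

(1) $\psi^\e$ exists for $t_0\le t\le T\e^{4/5}$. It is analytic in $x$ and does not vanish.

(2) For $t_0\le t\le0$ and all real $x$,
$$|n^\e-n|+|v^\e-v|\le C\e^{2/5}.$$

(3) Uniformly for $|x|\le K\e^{4/5}$ and $-K\e^{4/5}\le t\le T\e^{4/5}$,
\begin{equation}
c_0(n^\e-n_0)+iv^\e=\frac{3\kappa^2}{(1+\gamma_0)c_0}\ \e^{2/5}\ \Omega\Big(\kappa\,\frac{ix-c_0t}{\e^{4/5}}\Big)+O(\e^{3/5}).\label{final}
\end{equation}

(4) The same conclusions hold if $(n^\e,v^\e)(t_0)$ is modified by $O(\e^{7/5})$ in ${\cal A}_H$, for some $H>h_0(t_0)$.}
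\medskip

\noi{\bf Proof.} We treat the data of Part (4) from the start. Recall that $\e^{7/5}=\ell^{7/4}$.

\noi\underline{Part (1)}. Proposition 6.2 gives a solution of \eqref{mad} up to time $t_1$. At that time it differs from $(n,v)(t_1)$ by at most $C\ell^{7/4}$ in $|y|\le h_0(t_1)+\nu$. By \eqref{corr}, \eqref{sizes} and Taylor's formula, $(n^a,v^a)(t_1-M\ell)$ differs from $(n,v)(t_1)$ by at most $C\ell^2$ in such a strip. Since \eqref{mad} is autonomous, we may use $(n^\e,v^\e)(t_1)$, with $\chi=0$, as data for \eqref{aux} at time $t_1-M\ell$. Proposition 6.1 then continues the solution up to time $T\ell$. By \eqref{main} and \eqref{b4}, for $t\in I$ and real $x$,
\begin{equation}
\big|(n^\e,v^\e)(t+M\ell,x)-(n^a,v^a)(t,x)\big|\le C\ell^{7/4}(\delta^{-1}+\e\delta^{-2})\le C\ell^{3/4}.\label{cmp}
\end{equation}
By \eqref{mad} there is a function $S$ with $S_x=v^\e$, $S_t=V(e^{n^\e})+\e^2P[n^\e]-\frac12(v^\e)^2$ and $S(t_0,0)=0$. Then $\exp(n^\e/2+iS/\e)$ solves \eqref{nls}. The usual $L^2$ estimate of a difference shows that it is the only smooth solution with those data and with the same multiplier under $x\to x+2\pi$.

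\noi\underline{Part (2)} follows from Proposition 6.2, \eqref{cmp} and \eqref{a1}, together with the bound $|p_t|\le C\tau^{-1/2}$ on the real axis.

\noi\underline{Part (3)}. For $t\in I$ and real $x$ with $|t|+|x|\le C\ell$, we have $r\le C\ell^{1/2}$ and $|z-\zeta|\le C\ell^{3/2}$. By \eqref{s1} and \eqref{sizes}, $p^a(t,x)$ differs by at most $C\ell$ from
$$-b\,\ell^{1/2}\,Y(\zeta/\ell)=b\,(6/\kappa)^{1/2}\,\ell^{1/2}\ \Omega\Big(\kappa\,\frac{ix-c_0(t+M\ell)}\ell\Big).$$
By \eqref{kap}, $b(6/\kappa)^{1/2}=3\kappa^2/((1+\gamma_0)c_0)$. Finally $|Q(n^a)-c_0(n^a-n_0)|\le C\ell$. Since $\ell^{3/4}=\e^{3/5}$, \eqref{final} follows from \eqref{cmp}.\sq

\noi{\bf Remark 7.1.} Some restriction on $\arg b$ has to be expected. For an even solution whose cusp is a minimum of the amplitude, $b$ is negative. Among the five determinations of $\kappa$, the real one gives a profile whose sign at negative times is opposite to that of the limiting solution. The other four give profiles which do not have the symmetry of the data. On the other hand, we do not claim that (H2) and (H3) are optimal.

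\medskip
\noi{\bf Remark 7.2.} Formula \eqref{final} cannot hold uniformly up to $T=T_*$, where its right hand side is infinite. In the cubic case a spike of finite height forms at that point \cite{BT}, whereas in the quintic case the computations of \cite{DGKM} indicate blow-up. Part (1) shows that, whatever $V$ may be, no blow-up occurs before time $(T_*-o(1))\e^{4/5}$.

\section*{Appendix}

This appendix contains the proof of Proposition 4.1. We first describe how a catastrophe persists under perturbation.

Let $\Phi=(\cX,\cT)$ be a real solution of \eqref{hod}, regarded as a function of $p$ with $q=\bar p$. Suppose that $\cT$ has a nondegenerate critical point, and normalize it to $p=0$, $x=t=0$. By \eqref{hod}, $\cT_{pq}$ vanishes there, and
$$\p_q(i\cX-c_0\cT)=O_2,\qquad\p_p(i\cX-c_0\cT)=-2c_0\cT_p+O_2 .$$
Hence $i\cX-c_0\cT=p^2/b^2+O_3$ with $b^{-2}=-c_0\cT_{pp}(0)$. The scaling argument of Lemma 4.1 then gives a right inverse $p=-b\zeta^{1/2}+O(|\zeta|)$ of $\Phi$ in a half disc $t\le0$, $|\zeta|<\nu$, for either sign of $b$. The critical point and $b$ depend continuously on $\Phi$, and the constants are locally uniform, in the ${\cal C}^\infty$ topology.

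Suppose now that such maps converge in ${\cal C}^\infty$ to a map having a continuous right inverse on $[t_1,0]\times\mathbb T$, analytic except at the origin and of the above form there. Then they eventually have right inverses of the same kind. Indeed we use the previous inverse in a small half disc and the implicit function theorem outside a smaller one, and the two agree on the overlap by local uniqueness. This yields solutions satisfying (H1). If the limit has $\theta<\pi/4$ and a strict maximum at the cusp, so do they: near the cusp this follows from $\theta<\pi/4$, and elsewhere from uniform convergence.

\medskip
\noi\underline{Part (1)}. We take $t_1$ close to $0$. By Proposition 6.2 with $\e=0$, the perturbed solution exists up to $t_1$. Its Riemann invariants $(p_1,q_1)$ at that time are close to the unperturbed ones in a strip $\Sigma=\{|y|<h_0(t_1)+\nu\}$. On the convex set
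$$\{(\alpha,\beta)\in\Sigma\times\Sigma:\ |\alpha-\beta|<\nu_1\}$$
we evaluate $\lambda$ and $\mu$ at $(p_1(\alpha),q_1(\beta))$. By uniform continuity they are holomorphic and distinct, for a small $\nu_1$ independent of $t_1$. We consider the linear problem
$$\hat x_\alpha=\mu\hat t_\alpha,\qquad\hat x_\beta=\lambda\hat t_\beta,\qquad(\hat x,\hat t)(\alpha,\alpha)=(\alpha,t_1).$$
It amounts to $(\mu-\lambda)\hat t_{\alpha\beta}=\lambda_\alpha\hat t_\beta-\mu_\beta\hat t_\alpha$, with $\hat t_\alpha=-\hat t_\beta=(\mu-\lambda)^{-1}$ on the diagonal. Integration along the segment $[\alpha,\beta]$ turns this into a Volterra system for $(\hat t_\alpha,\hat t_\beta)$, whose $j$-th iterate is locally bounded by $(C|\alpha-\beta|)^j/j!$. There is thus a unique holomorphic solution, which depends continuously on $(p_1,q_1)$. The map $\Phi(\alpha)=(\hat x,\hat t)(\alpha,\bar\alpha)$ is real. Any analytic right inverse $\alpha(t,x)$ with $\alpha(t_1,x)=x$ yields the solution $p=p_1(\alpha)$ of \eqref{riem}.

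For the unperturbed solution, let $\alpha(t,x)$ be the foot at time $t_1$ of the complex characteristic with speed $\lambda$ through the real point $(t,x)$. Followed backward, that characteristic remains in $|y|\le h_0$, by admissibility. Hence $\alpha$ is analytic except at the origin. The identity $\Phi(\alpha(t,x))=(x,t)$ holds near $t_1$ by uniqueness, and everywhere by analyticity. As $(t,x)\to0$ we have $p_1(\alpha)\to0$, so that $\alpha$ tends to one of the isolated zeros of $p_1$. That zero is simple, because $(\p_t+\lambda\p_x)p_x=-\lambda_xp_x$ and $p_x\ne0$ near the origin by \eqref{s1}. Thus $p$ is a coordinate near it, in which $\Phi=(\cX,\cT)$. The persistence argument now gives (H1) and (H2) for the perturbed solution.

The constants in Lemmas 4.1 and 4.2 are uniform under small perturbations, since $(\hat x,\hat t)$ converges in a complex domain. The function $\sigma-\eta\tau^2$ of the perturbed solution is therefore admissible on an interval of fixed length before its catastrophe. On a compact subinterval it is ${\cal C}^1$ close to $h_0$. Up to that subinterval $h_0$ itself remains admissible, by Proposition 6.2. Joining the two functions by a cutoff gives (H3).

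\medskip
\noi\underline{Part (2)}. We choose $n_0$ with $\gamma(n_0)>0$, and we put $p=af$ with $a>0$ small. On the annulus $1/10<|f+1|<3/2$ we solve the Dirichlet problem
$$\cT_{f\bar f}+a\,\frac{1+\gamma}{4c}(\cT_f+\cT_{\bar f})=0,\qquad\cT=c_0^{-1}\log|1-f^2|\quad\hbox{on the boundary},$$
and we define $\cX$ by \eqref{hod}. By elliptic regularity these functions are real analytic, and as $a\to0$ they converge locally in ${\cal C}^\infty$ to the pair given by
$$i\cX-c_0\cT=-\log(1-f^2).$$
We multiply $(\cX,\cT)$ by a real factor tending to one, so that the period of $\cX$ is exactly $2\pi$. The limit has the right inverse $f=-(1-e^{-\zeta})^{1/2}$ for $0\le\Re\zeta\le1$. It takes values in the annulus, it has $\theta=0$, and $\Re f<0$ except at the origin. By the persistence argument, for small $a$ we obtain a solution satisfying (H1), with $\theta$ small, whose amplitude at the critical time has a strict maximum at the cusp. Since $\gamma>0$ on its range, it satisfies (H2). By Lemma 4.2, it satisfies (H3) for $t_0$ close to the critical time.\sq

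\begin{thebibliography}{99}
\bibitem{AC} T. Alazard, R. Carles, Supercritical geometric optics for nonlinear Schr\"odinger equations, Arch. Ration. Mech. Anal. 194 (2009); arXiv:0704.2488.
\bibitem{BT} M. Bertola, A. Tovbis, Universality for the focusing nonlinear Schr\"odinger equation at the gradient catastrophe point: rational breathers and poles of the tritronqu\'ee solution to Painlev\'e I, Comm. Pure Appl. Math. 66 (2013).
\bibitem{Bo} P. Boutroux, Recherches sur les transcendantes de M. Painlev\'e et l'\'etude asymptotique des \'equations diff\'erentielles du second ordre, Ann. Sci. \'Ecole Norm. Sup. 30 (1913).
\bibitem{CEHL} R. Caflisch, N. Ercolani, T. Hou, Y. Landis, Multi-valued solutions and branch point singularities for nonlinear hyperbolic or elliptic systems, Comm. Pure Appl. Math. 46 (1993).
\bibitem{CG} T. Claeys, T. Grava, Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann-Hilbert approach, Comm. Math. Phys. 286 (2009).
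\bibitem{CHT} O. Costin, M. Huang, S. Tanveer, Proof of the Dubrovin conjecture and analysis of the tritronqu\'ee solutions of $P_I$, Duke Math. J. 163 (2014).
\bibitem{D} B. Dubrovin, On Hamiltonian perturbations of hyperbolic systems of conservation laws II: universality of critical behaviour, Comm. Math. Phys. 267 (2006).
\bibitem{DGK} B. Dubrovin, T. Grava, C. Klein, On universality of critical behavior in the focusing nonlinear Schr\"odinger equation, elliptic umbilic catastrophe and the tritronqu\'ee solution to the Painlev\'e-I equation, J. Nonlinear Sci. 19 (2009).
\bibitem{DGKM} B. Dubrovin, T. Grava, C. Klein, A. Moro, On critical behaviour in systems of Hamiltonian partial differential equations, J. Nonlinear Sci. 25 (2015).
\bibitem{Ga} P. Garabedian, Partial Differential Equations, Wiley, New York, 1964.
\bibitem{Ge} P. G\'erard, Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire, S\'eminaire EDP 1992--1993, \'Ecole Polytechnique.
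\bibitem{GV} J. Ginibre, G. Velo, Long range scattering and modified wave operators for some Hartree type equations III. Gevrey spaces and low dimensions, J. Differential Equations 175 (2001).
\bibitem{Gr} E. Grenier, Semiclassical limit of the nonlinear Schr\"odinger equation in small time, Proc. Amer. Math. Soc. 126 (1998).
\bibitem{HKN} N. Hayashi, K. Kato, P. Naumkin, On the scattering in Gevrey classes for the subcritical Hartree and Schr\"odinger equations, Ann. Scuola Norm. Sup. Pisa 27 (1998).
\bibitem{JK} N. Joshi, A. Kitaev, On Boutroux's tritronqu\'ee solutions of the first Painlev\'e equation, Stud. Appl. Math. 107 (2001).
\bibitem{LM} B.-Y. Lu, P. Miller, Universality near the gradient catastrophe point in the semiclassical sine-Gordon equation, Comm. Pure Appl. Math. 75 (2022).
\bibitem{SK} Y. Shizuta, S. Kawashima, Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation, Hokkaido Math. J. 14 (1985).
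\bibitem{Th} L. Thomann, Instabilities for supercritical Schr\"odinger equations in analytic manifolds, J. Differential Equations 245 (2008).
\end{thebibliography}

\end{document}
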